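\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\eps}{\epsilon}

\begin{document}

\begin{abstract}
We prove the endpoint $\ell^p$-improving estimate for the averages along the discrete paraboloid and along the discrete moment curve, in every dimension $n\ge2$. This determines the $\ell^p\to\ell^q$ norms of both operators, up to constant factors, for all $p\le q$.
\end{abstract}

\title[Endpoint $\ell^p$-improving estimates]{Endpoint $\ell^p$-improving estimates for the discrete paraboloid and the moment curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
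\maketitle

\section{Introduction and notation}

Dasu, Demeter and Langowski \cite{DDL} considered the averages
$$
A_N^Qf(x)=\frac1{N^{n-1}}\sum_{k\in\{1,\dots,N\}^{n-1}}f(x'+k,\,x_n+Q(k)),\qquad x=(x',x_n)\in\Z^n,
$$
along the paraboloid $Q(k)=k_1^2+\dots+k_{n-1}^2$. They showed that
\begin{equation}\label{eq:par}
\|A_N^Qf\|_{\ell^{p'}(\Z^n)}\lesssim N^{-(n+1)(\frac2p-1)}\|f\|_{\ell^p(\Z^n)}
\end{equation}
holds for $\frac{n+3}{n+1}<p\le2$ and fails for smaller $p$ below $\frac{n+3}{n+1}$. At $p=\frac{n+3}{n+1}$ their bound has an extra factor $N^\eps$, and they left open whether it is needed.

The starting point of \cite{DDL} was the same question for the moment curve $\gamma(t)=(t,t^2,\dots,t^n)$. Put
$$
\widetilde A_Nf(x)=\frac1N\sum_{t=1}^Nf(x+\gamma(t)),\qquad D=\frac{n(n+1)}2 .
$$
For $n\ge3$, Han, Kova\v c, Lacey, Madrid and Yang \cite{HKLMY} deduced from Vinogradov's mean value theorem \cite{BDG} that
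\begin{equation}\label{eq:mom}
\|\widetilde A_Nf\|_{\ell^{p'}(\Z^n)}\lesssim N^{-D(\frac2p-1)}\|f\|_{\ell^p(\Z^n)}
\end{equation}
when $2-\frac2{2D+1}<p\le2$. The expected range is $2-\frac1D\le p\le 2$, see \cite{DDL} and \cite[Conjecture 1]{DHV}. On the other side of the critical exponent, bounds that are sharp up to $N^\eps$ were found for $p\le\frac74$ by Dendrinos, Hughes and Vitturi \cite{DHV}, and for $p\le2-\frac1{n+1}$ by Hughes \cite{Hu}. To our knowledge the critical exponent has not been reached for any $n\ge3$, even with a loss of $N^\eps$.

\smallskip
We settle both problems, endpoints included.

\begin{thm}[Endpoint for the paraboloid]\label{thm:par}
Let $n\ge2$ and let $Q$ be any nondegenerate quadratic form in $n-1$ variables with integer coefficients. Then \eqref{eq:par} holds for $p=\frac{n+3}{n+1}$. Moreover, for all $1\le p\le q\le\infty$,
$$
\|A_N^Q\|_{\ell^p\to\ell^q}\simeq N^{-(n+1)(\frac1p-\frac1q)}+N^{-\frac{n-1}p}+N^{-\frac{n-1}{q'}}.
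$$
\end{thm}

\begin{thm}[Endpoint for the moment curve]\label{thm:mom}
Let $n\ge2$. Then \eqref{eq:mom} holds for $2-\frac1D\le p\le2$. Moreover, for all $1\le p\le q\le\infty$,
$$
\|\widetilde A_N\|_{\ell^p\to\ell^q}\simeq N^{-D(\frac1p-\frac1q)}+N^{-\frac1p}+N^{-\frac1{q'}}.
$$
\end{thm}

On the way to Theorem \ref{thm:mom} we prove a version that loses $N^\eps$ but allows an arbitrary set of parameters. It confirms \cite[Conjecture 1.2]{Hu} for the moment curve.

\begin{thm}\label{thm:eps}
Let $n\ge2$, let $\cN\subset\{1,\dots,N\}$ be nonempty, and put $\widetilde A_\cN f(x)=|\cN|^{-1}\sum_{t\in\cN}f(x+\gamma(t))$. For all $1\le p\le q\le\infty$ and $\eps>0$,
$$
\|\widetilde A_\cN\|_{\ell^p\to\ell^q}\lesssim_\eps N^\eps\Big(|\cN|^{-D(\frac1p-\frac1q)}+|\cN|^{-\frac1p}+|\cN|^{-\frac1{q'}}\Big).
$$
\end{thm}

The conjectures in \cite{DHV,Hu} are stated for general polynomial curves. We do not address the other curves, nor the possible removal of $N^\eps$ from Theorem \ref{thm:eps}.

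\smallskip
The upper bounds in each theorem follow from a single estimate. Each operator $A$ above is an average of $R$ distinct translates, where $R$ is $N^{n-1}$, $N$ or $|\cN|$. Hence
$$
\|A\|_{\ell^1\to\ell^1}=\|A\|_{\ell^\infty\to\ell^\infty}=1,\qquad \|A\|_{\ell^1\to\ell^\infty}=R^{-1}.
$$
Let $\sigma=\frac{n+1}{n-1}$ in Theorem \ref{thm:par} and $\sigma=D$ in the other two. It is enough to show that
\begin{equation}\label{eq:crit}
\|A\|_{\ell^{p_c}\to\ell^{p_c'}}\lesssim R^{-1/p_c},\qquad p_c=2-\frac1\sigma,
\end{equation}
with an extra $N^\eps$ in the case of Theorem \ref{thm:eps}. Indeed, the point $(\frac1{p_c},\frac1{p_c'})$ splits the triangle $0\le\frac1q\le\frac1p\le1$ into three triangles. On each of them, one of $R^{-\sigma(1/p-1/q)}$, $R^{-1/p}$, $R^{-1/q'}$ agrees with the above bounds at all three vertices, and the Riesz--Thorin theorem applies.

\smallskip
Section \ref{sec:par} treats the paraboloid by a short argument. We take the Fourier transform in the last variable only, and combine a weak type bound for Gauss sums with the Lorentz space form of the Hausdorff--Young inequality. This is an operator-valued variant of H\"ormander's multiplier theorem \cite{Ho}. Weak type bounds for multipliers were used in this way for discrete fractional integrals by Stein and Wainger \cite{SW}; see also Pierce \cite{Pi} for quadratic forms.

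The main work is in Section \ref{sec:ent}, where we prove Theorem \ref{thm:eps}. Following Christ \cite{Ch} and \cite{DHV}, we seek a lower bound for the number of incidences between two sets in terms of the average degrees. We obtain it by estimating the entropy of a random incidence, one base $P$ digit at a time, for a suitable prime $P$. Several ideas are borrowed. Congruences modulo powers of a prime are the basis of the Linnik--Karatsuba method and of efficient congruencing \cite{W1}. Our partitions are $P$-adic analogues of the two-parameter balls of Tao and Wright \cite{TW}. The use of the Loomis--Whitney inequality at every scale comes from the multilinear Kakeya inequality \cite{BCT,Gu}, and the summation of entropies over scales is in the spirit of \cite{HS}.

The resulting incidence bound gains a power of $N$ away from the extremal configurations. In Section \ref{sec:rem} we combine this gain with classical major arc estimates to remove the $N^\eps$.

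\subsection*{Notation}
We write $e(t)=e^{2\pi it}$, $\T=\R/\Z$ and $\widehat f(\theta)=\sum_xf(x)e(x\cdot\theta)$. Constants implied by $\lesssim$, $\simeq$ and $O(\cdot)$ may depend on $n$, on $Q$ and on any parameters shown as subscripts. For discrete random variables, $H(U)$ is the Shannon entropy and $H(U\mid V)=H(U,V)-H(V)$. We write $U\sim V$ if $U$ and $V$ determine each other.

\section{Gauss sums and the proof of Theorem \ref{thm:par}}\label{sec:par}

Let $d=n-1$ and $w(k)=e^{-\pi|k|^2/N^2}$, and put
$$
G(t,y)=\sum_{k\in\Z^d}w(k)e(tQ(k)+y\cdot k),\qquad t\in\T,\quad y\in\T^d.
$$
Let $\rho(t)$ be the length of a shortest nonzero vector in the unimodular planar lattice $\Lambda_t=\{(h/N,\,N(th-l)):h,l\in\Z\}$. The next lemma is a form of the classical estimate for Gauss sums.

\begin{lem}\label{lem:gauss}
We have $|G(t,y)|\lesssim(N/\rho(t))^{d/2}$. Moreover, $|\{t\in\T:\rho(t)<u\}|\le2u^2$ for all $u>0$.
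\end{lem}

\begin{proof}
Write $Q(k)=\frac12k\cdot Bk$, with $B$ a nonsingular symmetric integer matrix. Expand $|G|^2$ as a sum over pairs $(k+h,k)$ and note that
$$
w(k+h)w(k)=e^{-\pi|h|^2/(2N^2)}e^{-2\pi|k+h/2|^2/N^2}.
$$
Poisson summation in $k$ gives
$$
|G(t,y)|^2\le N^d\sum_{h,l\in\Z^d}e^{-\frac\pi2(|h|^2/N^2+N^2|tBh-l|^2)}\le N^d\Big(\sum_{v\in\Lambda_t}e^{-c|v|^2}\Big)^d
$$
for some $c=c(Q)>0$. In the last step we used that $h\mapsto Bh$ is injective and that $|h|\gtrsim|Bh|$. The lattice $\Lambda_t$ lies on parallel lines at distance $1/\rho$ from each other, with spacing $\rho$ along each line. Also $\rho\lesssim1$ by Minkowski's theorem. So the last sum is $\lesssim(1+\rho)(1+1/\rho)\lesssim1/\rho$.

For the second claim we may assume $u\le1$. If $\rho(t)<u$, there is an integer $1\le h<uN$ with $\operatorname{dist}(th,\Z)<u/N$. For each $h$ this holds on a set of measure at most $2u/N$.
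\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{thm:par}]
Let $p=\frac{n+3}{n+1}$, so that $p'=\frac{d+4}2$. Put
$$
\mathcal Af(x)=\sum_{k\in\Z^d}w(k)f(x'+k,x_n+Q(k)).
$$
Since $|A_N^Qf|\lesssim N^{-d}\mathcal A|f|$, the estimate \eqref{eq:crit} will follow if we show that
\begin{equation}\label{eq:bil}
|\langle\mathcal Af,g\rangle|\lesssim N^{d/p'}\|f\|_{\ell^p}\|g\|_{\ell^p}
\end{equation}
for finitely supported $f$ and $g$.

Let $f_t(x')=\sum_{x_n}f(x',x_n)e(-tx_n)$. Then $(\mathcal Af)_t=\mathcal A_tf_t$, where
$$
\mathcal A_t\phi(x')=\sum_kw(k)e(tQ(k))\phi(x'+k).
$$
The operator $\mathcal A_t$ has norm at most $1$ from $\ell^1$ to $\ell^\infty$, and its norm on $\ell^2$ is $\sup_y|G(t,y)|$. By Lemma \ref{lem:gauss} and interpolation, $\|\mathcal A_t\|_{\ell^p\to\ell^{p'}}\lesssim(N/\rho(t))^{d/p'}$. Parseval's identity in $x_n$ now gives
\begin{equation}\label{eq:pars}
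|\langle\mathcal Af,g\rangle|\lesssim N^{d/p'}\int_\T\|f_t\|_{\ell^p(\Z^d)}\|g_t\|_{\ell^p(\Z^d)}\,\rho(t)^{-d/p'}dt .
\end{equation}

By Lemma \ref{lem:gauss}, the decreasing rearrangement of $\rho^{-d/p'}$ at $s$ is $O(s^{-d/(2p')})$. Our choice of $p$ makes $\frac d{2p'}=1-\frac2{p'}$. The Hardy--Littlewood rearrangement inequality therefore shows that, for $\phi:\Z\to\mathbb C$,
$$
\int_\T|\widehat\phi(-t)|^2\rho(t)^{-d/p'}dt\lesssim\|\widehat\phi\|^2_{L^{p',2}(\T)}\lesssim\|\phi\|^2_{\ell^{p,2}(\Z)}\lesssim\|\phi\|^2_{\ell^p(\Z)}.
$$
The middle inequality is the real interpolation of the $\ell^1\to L^\infty$ and $\ell^2\to L^2$ bounds for the Fourier transform, and the last one holds since $p\le2$. By Minkowski's inequality, again because $p\le2$,
$$
\Big(\int_\T\|f_t\|_{\ell^p}^2\,\rho(t)^{-d/p'}dt\Big)^{p/2}\le\sum_{x'}\Big(\int_\T|f_t(x')|^2\rho(t)^{-d/p'}dt\Big)^{p/2}\lesssim\|f\|_{\ell^p(\Z^n)}^p .
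$$
The same holds for $g$, and \eqref{eq:bil} follows from \eqref{eq:pars} by the Cauchy--Schwarz inequality.
\end{proof}

The matching lower bounds are checked at the end of Section \ref{sec:rem}.

\section{Entropy estimates and the proof of Theorem \ref{thm:eps}}\label{sec:ent}

Fix $\cN\subset\{1,\dots,N\}$. For finite nonempty sets $E,F\subset\Z^n$ let
$$
\Omega=\{(x,t)\in E\times\cN:x+\gamma(t)\in F\},\qquad I=I(E,F)=|\Omega|,
$$
and put $\alpha=I/|E|$, $\beta=I/|F|$. Note that $\alpha,\beta\le|\cN|$ and $I(E,F)=I(-F,-E)$. The key estimate of the paper is the following.

\begin{prop}\label{prop:key}
Let $\delta,\eps>0$. If $\alpha\ge N^\delta$, then
$$
I\gtrsim_{\delta,\eps}N^{-\eps}\,\alpha\beta^n\Big(\frac{\alpha\beta}{|\cN|}\Big)^{\binom n2}.
$$
\end{prop}

\subsection{Choice of the prime}
Let $P$ be a prime with $P^K>N$, and let $\Omega'\subset\Omega$. A \emph{node of level $k$} is a nonempty set of the form
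$$
\{(x,t)\in\Omega':x=x_0,\ t\equiv t_0\bmod P^k\}.
$$
Its \emph{children} are the nodes of level $k+1$ contained in it. The nodes of level $K$ are single points. We call $\Omega'$ \emph{regular} if, for each $0\le k<K$, all nodes of level $k$ have the same number $R_k$ of children. In this case we say that $k$ is \emph{branching} if $R_k>n$.

The next lemma combines the counting argument of Gallagher's larger sieve \cite{Ga} with a standard regularization of trees, as in \cite{Bo}.

\begin{lem}\label{lem:reg}
Let $K\ge1/\delta$ be an integer and $\alpha\ge N^\delta$, and let $N$ be sufficiently large in terms of $K$ and $n$. There are a prime $P\in(N^{1/K},2N^{1/K}]$ and a regular set $\Omega'\subset\Omega$ such that $|\Omega'|\gtrsim_K(\log N)^{-K}I$ and $0$ is branching.
\end{lem}

\begin{proof}
Let $\Omega_x=\{t:(x,t)\in\Omega\}$. Discard the pairs $(x,t)$ with $|\Omega_x|<\alpha/2$. At least $I/2$ pairs remain. For each of them let $\pi_P(x,t)$ be the proportion of $t'\in\Omega_x$ with $t'\equiv t\bmod P$.

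The interval $(N^{1/K},2N^{1/K}]$ contains $\gtrsim N^{1/K}/\log N$ primes, and fewer than $K$ of them divide a given nonzero difference $t-t'$. Hence the average of $\pi_P(x,t)$ over these primes is $\lesssim_KN^{-1/K}\log N$. We can therefore fix $P$ so that at least $I/4$ pairs satisfy $\pi_P(x,t)\le N^{-1/(2K)}$. Keep only these pairs.

Now do the following for $k=K-1,\dots,0$ in turn. Sort the nodes of level $k$ by the largest power of $2$ not exceeding their number of children. Keep only the class containing the most points, and delete children until the number of children of each node equals that power of $2$. At this stage all nodes of level $k+1$ have the same size, so a proportion $\gtrsim1/\log N$ of the points survives. The levels treated earlier are unaffected.

We end up with a regular set $\Omega'$ of the required size. If $R_0\le n$, then $|\Omega'|\le nN^{-1/(2K)}I$, which is impossible for large $N$.
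\end{proof}

\subsection{Digits and partitions}
Fix $P$ and $\Omega'$ as in Lemma \ref{lem:reg}. Since $N$ is large, $P>n$. Let $(X,T)$ be uniformly distributed on $\Omega'$, and let $Y=X+\gamma(T)$. Write
$$
T=\sum_{j\ge0}\xi_jP^j,\qquad 0\le\xi_j<P,\qquad T_k=\sum_{j<k}\xi_jP^j,
$$
and define
$$
a_k=H(\xi_k\mid X,T_k),\qquad b_k=H(\xi_k\mid Y,T_k).
$$
These numbers lie in $[0,\log P]$ and vanish for $k\ge K$. We set them equal to $0$ for $k<0$. For $J\subset\Z$ put $a(J)=\sum_{k\in J}a_k$ and $b(J)=\sum_{k\in J}b_k$. By the chain rule, $a(\Z)=H(T\mid X)$ and $b(\Z)=H(T\mid Y)$. By regularity, for $0\le k<K$ the digit $\xi_k$ is uniformly distributed on $R_k$ values given $(X,T_k)$. In particular $a_k=\log R_k$.

Let $L_t$ be the lower triangular matrix with entries $\binom ijt^{i-j}$, $1\le j\le i\le n$, and let $\Delta=\operatorname{diag}(P,P^2,\dots,P^n)$. For $t\in\Z$ we have $L_t\in GL_n(\Z)$, and the $j$th column of $L_t$ is $\gamma^{(j)}(t)/j!$. The binomial theorem gives
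\begin{equation}\label{eq:sym}
\begin{aligned}
\gamma(t+s)&=\gamma(t)+L_t\gamma(s),&\qquad L_{t+s}&=L_tL_s,\\
\gamma(Ps)&=\Delta\gamma(s),& L_{Ps}\Delta&=\Delta L_s .
\end{aligned}
\end{equation}
For $0\le k\le j$ define
\begin{align*}
X^{(k)}&=\Delta^{-k}L_{T_k}^{-1}X\in\mathbb Q^n,\\
Z_{k,j}&=\big(T_k,\ X^{(k)}\bmod P^{j-k}\Z^n\big),\\
W_{k,j}&=\lfloor P^{k-j}X^{(k)}\rfloor\bmod P\ \in\F_P^n,
\end{align*}
where the integer part is taken in each coordinate. Thus $W_{k,j}$ is the next digit of $X^{(k)}$, and $Z_{k,j+1}\sim(Z_{k,j},W_{k,j})$. Both $Z_{k,j}$ and $W_{k,j}$ are functions of $(X,T_k)$.

To see the effect of increasing $k$, let $m\ge1$ and put
\begin{equation}\label{eq:u}
u=P^{-k}(T_{k+m}-T_k),\qquad X'=L_u^{-1}X^{(k)}.
\end{equation}
By \eqref{eq:sym} we have $X^{(k+m)}=\Delta^{-m}X'$. Hence, for $j\ge k+m$,
\begin{equation}\label{eq:change}
\begin{aligned}
(Z_{k,j},u)&\sim\big(T_k,\ u,\ (X'_l\bmod P^{j-k})_{l=1}^n\big),\\
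Z_{k+m,j}&\sim\big(T_k,\ u,\ (X'_l\bmod P^{j-k+(l-1)m})_{l=1}^n\big).
\end{aligned}
\end{equation}
It follows that $H(Z_{k,j})$ is nondecreasing in both indices.

For $s\in\F_P$ let $V_r(s)\subset\F_P^n$ be the span of the first $r$ columns of $L_s$, with $V_0(s)=\{0\}$. If $0\le r<n$ and $s_0,\dots,s_{n-r}$ are distinct, then
\begin{equation}\label{eq:trans}
V_r(s_0)\oplus V_1(s_1)\oplus\dots\oplus V_1(s_{n-r})=\F_P^n .
\end{equation}
Indeed, suppose that $c$ is orthogonal to all of these spaces. Then the polynomial $c\cdot\gamma'(s)$, of degree less than $n$, has $n$ zeros counted with multiplicity. So it is zero, and $c=0$ since $P>n$.

\subsection{Entropy gained at a branching digit}
We will use the following observation twice. Suppose that $s$ is a function of $S$ and that $\phi$ is a function of $(W,s)$. Then
\begin{equation}\label{eq:info}
\left.\begin{aligned}
&H(\phi\mid Z,s)-H(\phi\mid Z,S)\\
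&H(W\mid\phi,Z,s)-H(W\mid\phi,Z,S)
\end{aligned}\right\}\le H(S\mid Z)-H(S\mid Z,W).
\end{equation}
This holds because both expressions on the left are nonnegative, and their sum is
$$
H(W\mid Z,s)-H(W\mid Z,S)\le H(W\mid Z)-H(W\mid Z,S)=H(S\mid Z)-H(S\mid Z,W).
$$

\begin{lem}\label{lem:digit}
Let $k$ be branching. There are numbers $\eta_j\ge0$, $j\ge k$, with $\sum_j\eta_j\le(n+2)\log P$, such that
$$
H\big(W_{k,j}\bmod V_r(\xi_k)\,\big|\,Z_{k,j},\xi_k\big)\ge(n-r)(b_j-\eta_j)
$$
for all $j\ge k$ and $0\le r<n$.
\end{lem}

\begin{proof}
The choice $\eta_k=\log P$ takes care of $j=k$. Let $j>k$, and abbreviate $Z=Z_{k,j}$ and $W=W_{k,j}$. We first show that
\begin{equation}\label{eq:line}
H\big(W\,\big|\,W\bmod V_1(\xi_k),Z,\xi_k\big)\ge b_j .
\end{equation}
Put $i=j-k\ge1$, $v=P^{-k}(T-T_k)$ and $v_0=P^{-k}(T_j-T_k)$. By \eqref{eq:sym},
$$
X^{(k)}=\Delta^{-k}L_{T_k}^{-1}\big(Y-\gamma(T_k)\big)-\gamma(v).
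$$
We have $v\equiv v_0+P^i\xi_j\bmod P^{i+1}$ and $v_0\equiv\xi_k\bmod P$. Since $2i\ge i+1$, Taylor's formula gives $\gamma(v)\equiv\gamma(v_0)+P^i\xi_j\gamma'(\xi_k)\bmod P^{i+1}$. Thus
$$
X^{(k)}\equiv c-P^i\xi_j\gamma'(\xi_k)\mod P^{i+1}\Z^n,
$$
where $c$ is a function of $(Y,T_j)$. So $(Y,T_j)$ determines $Z$, $\xi_k$ and $W\bmod V_1(\xi_k)$. Moreover $(Y,T_j,W)\sim(Y,T_j,\xi_j)$, because the first coordinate of $\gamma'$ is $1$. The left side of \eqref{eq:line} is therefore at least $H(W\mid Y,T_j)=b_j$.

Next we produce transversal directions. Given $(X,T_k)$, list the $R_k>n$ possible values of $\xi_k$ in increasing cyclic order. For $0\le l\le n$, let $s_l$ be the value $l$ places after $\xi_k$. Then $s_0=\xi_k$, and the entries of $\bs=(s_0,\dots,s_n)$ are distinct. Each triple $(X,T_k,s_l)$ has the same distribution as $(X,T_k,\xi_k)$. Hence \eqref{eq:line} holds with $s_l$ in place of $\xi_k$. Put
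$$
\eta_j=H(\bs\mid Z_{k,j})-H(\bs\mid Z_{k,j+1}),\qquad j>k .
$$
The sum of these numbers telescopes, and is at most $H(\bs)\le(n+1)\log P$. By \eqref{eq:info},
\begin{equation}\label{eq:lines}
H\big(W\,\big|\,W\bmod V_1(s_l),Z,\bs\big)\ge b_j-\eta_j .
\end{equation}

Finally, let $V^l=V_r(s_0)\oplus V_1(s_1)\oplus\dots\oplus V_1(s_l)$. By \eqref{eq:trans} and the chain rule,
\begin{align*}
H(W\bmod V^0\mid Z,\bs)&=\sum_{l=1}^{n-r}H\big(W\bmod V^{l-1}\,\big|\,W\bmod V^l,Z,\bs\big)\\
&\ge\sum_{l=1}^{n-r}H\big(W\bmod V^{l-1}\,\big|\,W\bmod V_1(s_l),Z,\bs\big).
\end{align*}
Since $V^{l-1}\cap V_1(s_l)=\{0\}$, the $l$th term equals the left side of \eqref{eq:lines}. Conditioning on $s_0$ instead of $\bs$ can only increase the entropy of $W\bmod V^0$, and the lemma follows.
\end{proof}

We now increase the two indices of $Z_{k,j}$ separately. The point of the next lemma is that its error terms do not depend on $j$ or $m$.

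\begin{lem}\label{lem:moves}
Let $k$ be branching, $m\ge1$ and $j\ge k+m$. Then
\begin{equation}\label{eq:move1}
H(Z_{k,j})-H(Z_{k,k})\ge n\,b([k,j))-O(\log P)
\end{equation}
and
\begin{multline}\label{eq:move2}
H(Z_{k+m,j})-H(Z_{k,j})\ge a([k,k+m))\\
+\sum_{r=1}^{n-1}(n-r)\,b\big([j+(r-1)m,\,j+rm)\big)-O(\log P).
\end{multline}
\end{lem}

\begin{proof}
The left side of \eqref{eq:move1} equals $\sum_{k\le i<j}H(W_{k,i}\mid Z_{k,i})$. So \eqref{eq:move1} follows from Lemma \ref{lem:digit} with $r=0$.

To prove \eqref{eq:move2}, let $u$ and $X'$ be as in \eqref{eq:u}. For $0\le h\le(n-1)m$ put
$$
U_h=\big(T_k,\ u,\ (X'_l\bmod P^{j-k+\min\{h,(l-1)m\}})_{l=1}^n\big).
$$
By \eqref{eq:change}, $U_0\sim(Z_{k,j},u)$ and $U_{(n-1)m}\sim Z_{k+m,j}$. Hence the left side of \eqref{eq:move2} equals
\begin{equation}\label{eq:chain}
H(u\mid Z_{k,j})+\sum_{0\le h<(n-1)m}H(U_{h+1}\mid U_h).
\end{equation}

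Suppose that $(r-1)m\le h<rm$. The pair $(Z_{k,j+h},u)$ determines $U_h$. Given this pair, knowing $U_{h+1}$ amounts to knowing the last $n-r$ coordinates of $L_u^{-1}W_{k,j+h}$. Since $u\equiv\xi_k\bmod P$, this is the same as knowing $W_{k,j+h}\bmod V_r(\xi_k)$. By \eqref{eq:info} with $S=u$ and $s=\xi_k$, and by Lemma \ref{lem:digit},
\begin{align*}
H(U_{h+1}\mid U_h)&\ge H\big(W_{k,j+h}\bmod V_r(\xi_k)\,\big|\,Z_{k,j+h},u\big)\\
&\ge(n-r)(b_{j+h}-\eta_{j+h})-\big[H(u\mid Z_{k,j+h})-H(u\mid Z_{k,j+h+1})\big].
\end{align*}
When we insert this into \eqref{eq:chain}, the terms involving $u$ telescope to
$$
H(u\mid Z_{k,j+(n-1)m})\ge H(u\mid X,T_k)=a([k,k+m)).
$$
The terms $\eta_{j+h}$ contribute $O(\log P)$ in total.
\end{proof}

\subsection{Summation over scales}
The intervals on which $b$ is evaluated in \eqref{eq:move2} are shifted by multiples of $m$. An energy increment argument provides a value of $m$ for which the shifts are harmless.

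\begin{lem}\label{lem:shift}
Let $M\ge2$ be an integer and $K=M^{2M^2}$. There is a divisor $m$ of $K$ with $M\le m\le K/M$ such that
$$
|b(J+h)-b(J)|\lesssim M^{-1}K\log P
$$
whenever $0\le h\le nm$ and $J$ is a union of at most $K/m$ intervals.
\end{lem}

\begin{proof}
After dividing by $\log P$, we may assume that $b$ takes values in $[0,1]$. For $0\le s\le M^2$, let $b^s$ be obtained by averaging $b$ over each interval $[lM^{2s},(l+1)M^{2s})$, $l\in\Z$. These sequences are supported in $[0,K)$, and their consecutive differences are orthogonal. So there is $s<M^2$ with $\|b^s-b^{s+1}\|_{\ell^2}^2\le K/M^2$, and hence $\|b^s-b^{s+1}\|_{\ell^1}\le K/M$.

Take $m=M^{2s+1}$. The sums of $b$ and $b^s$ over an interval differ by at most $2M^{2s}$. Their sums over $J$, or over $J+h$, therefore differ by at most $2K/M$. The sequence $b^{s+1}$ has at most $2K/(mM)$ jumps, so $\|b^{s+1}(\cdot+h)-b^{s+1}\|_{\ell^1}\le2nK/M$. The lemma follows from the triangle inequality.
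\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $M$ be large in terms of $\delta$, $\eps$ and $n$, and let $K=M^{2M^2}$. We may assume that $N$ is large in terms of $K$. Take $P$ and $\Omega'$ from Lemma \ref{lem:reg}, and $m$ from Lemma \ref{lem:shift}.

Let $k_1=0$, and let $k_{l+1}$ be the least branching index that is at least $k_l+m$. The process stops at some $k_\nu$ with $\nu\le K/m$, and we put $k_{\nu+1}=K+m$. The intervals $J_l=[k_l,k_l+m)$ are disjoint, and $J=J_1\cup\dots\cup J_\nu$ contains every branching index. For $1\le l\le\nu$ we apply Lemma \ref{lem:moves} with $k=k_l$ and $j=k_{l+1}$. Since $H(Z_{j,j})\ge H(Z_{k+m,j})$, we get
\begin{multline*}
H(Z_{k_{l+1},k_{l+1}})-H(Z_{k_l,k_l})\ge a(J_l)+n\,b([k_l,k_{l+1}))\\
+\sum_{r=1}^{n-1}(n-r)\,b\big(J_{l+1}+(r-1)m\big)-O(\log P).
\end{multline*}
Now sum over $l$. The left side is at most $H(X,T)$. On the right side, inserting the missing terms with $J_1$ costs $O(m\log P)$, and $\nu+m\le2K/M$. Using Lemma \ref{lem:shift} and $K\log P\le\log N+K$, we find that
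$$
H(X,T)\ge a(J)+nH(T\mid Y)+\binom n2b(J)-O(M^{-1}\log N+K).
$$

Outside $J$ we have $a_k\le\log n$, so $a(J)\ge H(T\mid X)-K\log n$. Also, $H(\xi_k\mid T_k)\ge\max\{a_k,b_k\}$ for every $k$. Therefore
$$
H(T)\ge a(J)+b(\Z\setminus J)=a(J)+H(T\mid Y)-b(J).
$$
Combining these estimates gives
\begin{multline*}
H(X,T)\ge H(T\mid X)+nH(T\mid Y)\\
+\binom n2\big(H(T\mid X)+H(T\mid Y)-H(T)\big)-O(M^{-1}\log N+K),
\end{multline*}
where the implied constant depends only on $n$. Finally, $H(X,T)=H(Y,T)=\log|\Omega'|\le\log I$ and $H(T)\le\log|\cN|$, while
$$
H(T\mid X)\ge\log\frac{|\Omega'|}{|E|},\qquad H(T\mid Y)\ge\log\frac{|\Omega'|}{|F|}.
$$
Since $|\Omega'|\gtrsim_K(\log N)^{-K}I$ and $M$ is large, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eps}]
Let $p=2-\frac1D$. We claim that
$$
I\gtrsim_\eps N^{-\eps}(\alpha\beta)^D|\cN|^{1-D}.
$$
If $\alpha\ge N^{\eps/D}$, this follows from Proposition \ref{prop:key} and $\alpha\le|\cN|$, because $D=n+\binom n2$. Otherwise the right side is at most $\beta\le I$. The claim implies that
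\begin{equation}\label{eq:rwt}
I(E,F)\lesssim_\eps N^\eps|\cN|^{1/p'}(|E||F|)^{1/p}.
\end{equation}

Let $f,g\ge0$ be finitely supported, with $\|f\|_{\ell^p}=\|g\|_{\ell^p}=1$. List the support of $g$ in decreasing order of the values of $g$. For $u=1,2,4,\dots$, let $E_u$ consist of the points in positions $u,\dots,2u-1$. Then $|E_u|\le u$, and $g\le u^{-1/p}$ on $E_u$. Define $F_v$ from $f$ in the same way. We have
\begin{equation}\label{eq:dyadic}
|\cN|\,\langle\widetilde A_\cN f,g\rangle\le\sum_{u,v}(uv)^{-1/p}I(E_u,F_v).
\end{equation}
There are $O(\log^2(2N))$ terms with $u,v\le N^{2D-1}$, and we estimate them by \eqref{eq:rwt}. For the others we use $I(E_u,F_v)\le N\min\{u,v\}$. Their sum is $O(1)$, since $\frac2p-1=\frac1{2D-1}$. This proves \eqref{eq:crit} with a loss of $N^\eps$.
\end{proof}

\section{$\eps$-removal and the proof of Theorem \ref{thm:mom}}\label{sec:rem}

For $n=2$ the moment curve is the parabola, which is covered by Theorem \ref{thm:par}. From now on $n\ge3$ and $\cN=\{1,\dots,N\}$. Put
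$$
S_N(\theta)=\sum_{t=1}^Ne(\theta\cdot\gamma(t)),\qquad\kappa=\frac1{4n^2}.
$$
The following major arc bound is standard; compare \cite[Lemma 7.1]{W2}.

\begin{lem}\label{lem:major}
We have
$$
\int_{\{\theta\in\T^n:\,|S_N(\theta)|\ge N^{1-\kappa}\}}|S_N(\theta)|^{2D-2}d\theta\lesssim N^{D-2}.
$$
\end{lem}

\begin{proof}
We may assume that $N$ is large. By \cite[Theorem 4]{Ba}, if $|S_N(\theta)|\ge N^{1-\kappa}$, then there are integers $q,a_1,\dots,a_n$ with
$$
1\le q\le N^{1/2},\qquad|q\theta_j-a_j|\le N^{1/2-j}\quad(1\le j\le n).
$$
We may assume that $\gcd(q,a_1,\dots,a_n)=1$. Put
$$
C(q,a)=\frac1q\sum_{t=1}^qe(a\cdot\gamma(t)/q),\qquad\Phi_N(\zeta)=\int_0^Ne(\zeta\cdot\gamma(t))\,dt .
$$
By \cite[Theorem 7.2]{Va}, $S_N(\theta)=C(q,a)\Phi_N(\theta-a/q)+O(N^{1/2})$. Hence $|S_N(\theta)|\le2|C(q,a)\Phi_N(\theta-a/q)|$. With $s=2D-2$, a change of variables bounds our integral by
$$
2^sN^{s-D}\Bigg(\sum_{q\ge1}\ \sum_{\substack{a\bmod q\\ \gcd(q,a_1,\dots,a_n)=1}}|C(q,a)|^s\Bigg)\int_{\R^n}|\Phi_1(\zeta)|^sd\zeta .
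$$
These are the singular series and the singular integral of Tarry's problem. For $n\ge3$ they converge when $s>D+2$ and $s>D+1$ respectively, see \cite[Theorems 2.4 and 1.3]{ACK}. Both conditions hold because $D\ge6$.
\end{proof}

We can now prove an incidence bound with no loss of $N^\eps$.

\begin{prop}\label{prop:inc}
Let $\tau=\frac{2D-1}{4D-4}$. For all finite $E,F\subset\Z^n$,
$$
I(E,F)\lesssim|E|+|F|+N^{D+1}\Big(\frac{|E||F|}{N^{2D}}\Big)^\tau .
$$
\end{prop}

\begin{proof}
By symmetry we may assume that $\alpha\le\beta$. We may also assume that $\alpha\ge2$, since otherwise $I\le2|E|$. Let $\lambda=\sqrt{\alpha\beta}=I(|E||F|)^{-1/2}$. It suffices to show that
\begin{equation}\label{eq:goal}
I\gtrsim\lambda^{2D-1}N^{2-D},
\end{equation}
which rearranges to the bound by the third term. We distinguish three cases.

\smallskip
\emph{Case 1: $\alpha\le N^{1/(2D)}$.} A nonzero difference $\gamma(t)-\gamma(t')$ determines $t$ and $t'$. Hence, by convexity,
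$$
|E|\alpha(\alpha-1)\le\sum_{x\in E}|\Omega_x|(|\Omega_x|-1)\le|F|^2 .
$$
This gives $I\ge\alpha\beta^2/2$. On the other hand, since $\beta\le N$,
$$
\lambda^{2D-1}N^{2-D}\le\alpha\beta^2\cdot\alpha^{D-3/2}N^{-1/2}\le\alpha\beta^2 .
$$

\emph{Case 2: $\lambda\ge2N^{1-\kappa}$.} We have $I=\int_{\T^n}S_N\,\widehat{\mathbf 1_E}\,\overline{\widehat{\mathbf 1_F}}$. By Plancherel's theorem, the region where $|S_N|\le\lambda/2$ contributes at most $\frac\lambda2(|E||F|)^{1/2}=I/2$. Lemma \ref{lem:major} then gives
$$
\frac I2\le|E||F|\int_{\{|S_N|>\lambda/2\}}|S_N|\lesssim\frac{I^2}{\lambda^2}\,\lambda^{3-2D}N^{D-2},
$$
which is \eqref{eq:goal}.

\smallskip
\emph{Case 3: $\alpha>N^{1/(2D)}$ and $\lambda<2N^{1-\kappa}$.} We apply Proposition \ref{prop:key} with $\eps=\kappa$. Since $\alpha\beta^n\ge\lambda^{n+1}$, we obtain
$$
I\gtrsim N^{-\kappa}\lambda^{n+1}\Big(\frac{\lambda^2}N\Big)^{\binom n2}=N^{-\kappa}\Big(\frac N\lambda\Big)^{n-2}\lambda^{2D-1}N^{2-D}.
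$$
This implies \eqref{eq:goal}, because $n\ge3$ and $N/\lambda\gtrsim N^\kappa$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{thm:mom}]
Let $p=2-\frac1D$. To prove \eqref{eq:crit} we must show that the right side of \eqref{eq:dyadic} is $O(N^{1/p'})$. Write $\bar u=N^{-D}u$ and $\bar v=N^{-D}v$. Proposition \ref{prop:inc} and the trivial bound $I(E_u,F_v)\le N\min\{u,v\}$ give
$$
I(E_u,F_v)\lesssim\min\{u+v,Nu,Nv\}+N^{D+1}\min\{(\bar u\bar v)^\tau,\bar u,\bar v\}.
$$
By symmetry in $u$ and $v$, the first term contributes at most
$$
2\sum_uu^{-1/p}\sum_{v\ge u}v^{-1/p}\min\{2v,Nu\}\lesssim\sum_uu^{-1/p}(Nu)^{1/p'}\lesssim N^{1/p'} .
$$
Since $D+1-\frac{2D}p=\frac1{p'}$, the second term contributes
$$
N^{1/p'}\sum_{u,v}(\bar u\bar v)^{-1/p}\min\{(\bar u\bar v)^\tau,\bar u,\bar v\}.
$$
We have $\frac12<\frac1p=\frac D{2D-1}<\tau$. So $(\frac1p,\frac1p)$ is an interior point of the triangle with vertices $(\tau,\tau)$, $(1,0)$ and $(0,1)$. It follows that, for some $c>0$, the minimum is at most $\bar u^{\frac1p\pm c}\,\bar v^{\frac1p\pm c}$ for all four choices of signs. The dyadic sum is therefore $O(1)$.
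\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems \ref{thm:par} and \ref{thm:mom}]
We use the standard examples, as in \cite{DDL,HKLMY}. Let $A$, $R$ and $\sigma$ be as in the introduction.

If $f$ is a unit mass at the origin, then $\|Af\|_{\ell^q}=R^{-1/q'}$. If $f$ is the indicator function of the $R$ points over which $A$ averages, then $Af(0)=1$ and $\|f\|_{\ell^p}=R^{1/p}$. These two examples give the terms $R^{-1/q'}$ and $R^{-1/p}$.

Finally, let $f$ be the indicator function of a box centered at the origin. Its sides are $CN,\dots,CN,CN^2$ for $A_N^Q$, and $CN,CN^2,\dots,CN^n$ for $\widetilde A_N$, where $C$ is a large constant. The box contains $\simeq R^\sigma$ lattice points, and $Af=1$ at a positive proportion of them. Hence $\|A\|_{\ell^p\to\ell^q}\gtrsim R^{-\sigma(1/p-1/q)}$.
\end{proof}

\end{document}
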